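\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\br}{\mathbf r}
\newcommand{\bk}{\mathbf k}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Tree}{Tree}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A stability theorem for the Landau levels\\ of an interacting metal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the Landau gaps of a two--dimensional lattice metal survive interactions that are much larger than the gaps themselves. The magnetic flux $b$ per plaquette may be as small as $e^{-c/|\la|}$, where $\la$ is the coupling constant. At even integer filling factors the many--body ground state is unique, has a gap of order $b$ uniformly in the volume, and has the Hall conductance of the free system. It is incompressible on an interval of chemical potentials almost as long as the cyclotron energy. The proof fixes the Fermi level in a gap of the interacting propagator by a counterterm, and then solves the resulting inversion equation.
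\end{abstract}

\section{Introduction}

A weak magnetic field breaks the spectrum of a two--dimensional metal into Landau levels. If $b$ is the flux per plaquette, the $q$th level lies at the energy whose Fermi curve encloses an area of about $2\pi qb$ \cite{On}, and neighbouring levels are separated by gaps of order $b$. These gaps cause the de Haas--van Alphen oscillations, by which Fermi surfaces are measured, and the integer quantum Hall effect. For independent electrons this picture is a theorem \cite{HS}. The interaction, however, does not become small with the field. A coupling $\la$ changes the dispersion relation by an amount of order $\la$ that varies along the Fermi curve, and so it mixes about $|\la|/b$ levels. Luttinger \cite{Lu} argued from formal perturbation theory that Landau quantization persists nevertheless. In this paper we prove that it does, at zero temperature, for $|\la|\le c/\log(1/b)$.

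The general theorems on the quantization of the Hall conductance \cite{AS,NTW,HM,BBDF} take a many--body gap as a hypothesis. The stability theorems for free fermion insulators \cite{GMP1,Ha,DS} need an interaction that is small on a scale set by the free gap. For our models they require $|\la|$ to be less than a positive power of $b$. This restriction was removed for the Haldane model \cite{GJMP,GMP2}, where the gap closes at conical points and the interaction is irrelevant. Here the gap closes along a whole curve and the interaction is marginal. We know of no earlier proof of a gap in this situation. At zero field and temperatures above $e^{-c/|\la|}$, two--dimensional metals were constructed in \cite{DR,BGM} by a decomposition into momentum sectors, which we do not use.

The proof has three ingredients. The first is the inversion method of Feldman, Salmhofer and Trubowitz \cite{FST}. One prescribes the interacting propagator, computes the counterterm that produces it, and recovers the given model by an iteration that preserves a ball in a strong norm and contracts in a weak one. The second is a proof that Landau gaps survive perturbations of the dispersion relation with just one small derivative. The third is a bound on the sum of all orders of the renormalized expansion. It rests on Hadamard's inequality in position space, which was brought to the many--fermion problem in \cite{MR,DMR}, and on the edge strengths of Bencz\'ur and Karger \cite{BK}.

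We now define the models and state the result.

\subsection{The models}

Let $b>0$, let $\Lambda=(\Z/L\Z)^2$ with $bL\in4\pi\mathbb N$, and let $\phi\in\R^2$ be a twist. For $\br\in\Z^2$ define, on $\ell^2(\Lambda)$,
\begin{equation}\label{W}
(W_\br\psi)(\bx)=e^{ib\,\bx\wedge\br/2+i\phi\cdot\br}\,\psi(\bx-\br).
\end{equation}
Then $W_\br W_{\br'}=e^{-ib\,\br\wedge\br'/2}W_{\br+\br'}$. For summable $f$ put $\pi(f)=\sum_\br f(\br)W_\br$. On the Fock space of spin $\frac12$ fermions on $\Lambda$, with number operator $N$, the Hamiltonian is
\begin{equation}
H=\sum_{\bx,\by,\sigma}\pi(E)(\bx,\by)\,c^*_{\bx\sigma}c_{\by\sigma}+\la\mathcal V,\qquad
\mathcal V=\frac12\sum_{\bx,\by,\sigma,\sigma'}v(\bx-\by)\,c^*_{\bx\sigma}c^*_{\by\sigma'}c_{\by\sigma'}c_{\bx\sigma},
\end{equation}
with $\la$ real. Twists that differ by an element of $\frac{2\pi}L\Z^2$ are gauge equivalent. If the ground state with a given particle number is simple for all $\phi$, these states form a line bundle over the torus of twists. Its Chern number is the \emph{Hall conductance}, in units of $e^2/h$ \cite{AS,NTW}. We orient the torus so that St\v reda's formula holds with a plus sign.

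\subsection{The class of dispersion relations and interactions}

The hopping $E$ has finite support and a real symbol $\hat E(\bk)=\sum_\br E(\br)e^{-i\bk\cdot\br}$. We assume:
\begin{itemize}
\item[(i)] $\nabla\hat E\ne0$ wherever $\hat E=0$;
\item[(ii)] $\{\bk\in\R^2:\hat E(\bk)\le0\}$ is the disjoint union of the translates under $2\pi\Z^2$ of one closed topological disc $\mathcal I$.
\end{itemize}
Neither convexity nor symmetry is required. For small $|e|$, let $A(e)$ be the area of the corresponding component of $\{\hat E\le e\}$, and put $\omega_c=2\pi/A'(0)$. The cyclotron energy is $\omega_cb$.

The potential $v$ is real, even and of finite support. An example is the Hofstadter--Hubbard model at any density strictly between zero and half filling: $v=\delta_0$ and $\hat E=-2\cos k_1-2\cos k_2-\mu_0$ with $-4<\mu_0<0$.

\subsection{The counterterm function}

Put
\begin{equation}
J=\log(1/b),\qquad R=\lceil J\rceil .
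\end{equation}
To a propagator $G$ we associate a counterterm $K(G)$, the sum of the two--legged skeleton diagrams of order at most $R$. It is defined in Section \ref{diagrams}. The model with propagator $G$ and counterterm $K(G)$ is the model $H-\mu N$ if
\begin{equation}\label{inv}
G^{-1}-K(G)=\partial_t+\pi(E)-\mu .
\end{equation}
This is the analogue of the equation $e+K^{(R)}(e)=E$ of \cite{FST}. It differs in three ways. The counterterm depends on the frequency. The order $R$ grows as $b\to0$, which will allow us to sum all the remaining orders. Finally, $\mu$ is one of the unknowns: what we prescribe is the position of the Fermi level among the Landau levels of $G$.

\subsection{The stability theorem}

\begin{theorem}\label{main}
Let $0<\eta<1$. There are $c,C>0$, depending only on $E$, $v$ and $\eta$, with the following property. Let $q\in\mathbb N$ and
\begin{equation}\label{hyp}
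b\le c,\qquad bL\ge1/c,\qquad|2\pi qb-A(0)|\le c,\qquad|\la|\log(1/b)\le c .
\end{equation}
For every twist there is an interval of length at least $(1-\eta)\omega_cb$ such that, for all $\mu$ in it, the lowest eigenvalue of $H-\mu N$ on Fock space is simple and is separated from the rest of the spectrum by at least $cb$. The interval lies within $C(|\la|+b)$ of $A^{-1}(2\pi qb)$. The ground state has $2q\cdot bL^2/2\pi$ particles, and its Hall conductance is $2q$.
\end{theorem}

The filling factor $2q$ is of order $1/b$. At density $\rho$ the gaps occur at $1/b=q/\pi\rho$, so their period in $1/b$ does not depend on the interaction. Theorem \ref{main} is deduced from the more detailed Theorem \ref{iter} in Section \ref{seciter}. Its scope is discussed in Section \ref{disc}.

From now on $\theta=\eta/7$, and constants $c,C$ depend only on $E$, $v$ and $\eta$. Any further dependence is shown by a subscript.

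\section{Preliminaries}

\subsection{Landau levels}

Let $\mathcal A$ be the $C^*$--algebra generated by the operators (\ref{W}) on $\ell^2(\Z^2)$, with $\phi=0$. It is defined for every real $b$, and it carries the trace $\tau(W_\br)=\delta_{\br,0}$. We identify $f\in\mathcal A$ with its coefficients $f(\br)=\tau(W_\br^*f)$ and write $\|f\|_2^2=\tau(f^*f)=\sum|f(\br)|^2$. Then
\begin{equation}\label{alg}
\|f\|\le\sum|f(\br)|,\qquad\|ff'\|_2\le\|f\|\,\|f'\|_2,\qquad|(ff')(\br)|\le\|f\|_2\|f'\|_2 .
\end{equation}
On summable elements $\pi$ is a $*$--homomorphism. Its range is the commutant of the magnetic translations, which are the operators (\ref{W}) with $-b$ for $b$ and $\phi=0$. An operator in the range has a preimage supported in $[-L/2,L/2]^2$, with boundary terms shared equally among equivalent points. We call it the \emph{lift}. Lifting is linear and commutes with the adjoint.

\begin{lemma}\label{landau}
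There are $e_*>0$ and $0<\eps\le\frac14$ such that the following holds for all small $b>0$. To every $S=S^*$ with $\sum(1+|\br|)|S(\br)|\le\eps$ belong numbers $e_1(S)<e_2(S)<\dots$ with these properties.
\begin{enumerate}
\item $e_{j+1}(S)-e_j(S)\ge(1-2\theta)\omega_cb$.
\item $|e_j(S)-e_j(S')|\le2\|S-S'\|\le e_*/8$. If $|e_j(0)|\le e_*$, then $A(e_j(0))=2\pi b(j-\frac12)$, and every solution in $[-e_*,e_*]$ of this equation is an $e_j(0)$.
\item If $|e|\le e_*$ and $|e-e_j(S)|\ge\theta\omega_cb$ for all $j$, then $e$ is not in the spectrum of $E+S$, and
\[
\tau\big(1(E+S<e)\big)=\frac b{2\pi}\,\#\{j:e_j(S)<e\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof} See Appendix \ref{app}. \end{proof}

Note that $\eps$ does not depend on $b$. By (\ref{hyp}) we may assume $|e_q(0)|\le e_*/4$.

\subsection{Norms}

For $x=(t,\bx)$ let $|x|=|t|+|x_1|+|x_2|$. An integral over $x$ includes the sum over $\bx$. Let $a=c_0b$, with $c_0$ fixed in Lemma \ref{prop}. We consider self--energies $\Sigma$ on $\R\times\Z^2$ that are the sum of an integrable function and a term $\delta(t)\Sigma_0(\bx)$, and that are self--adjoint in $\mathcal A$ at each time. Put
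\begin{equation}
|\Sigma|_0=\int|\Sigma|,\qquad|\Sigma|_1=\int(1+|x|)e^{2a|x|}|\Sigma|,\qquad\mathcal S=\{\Sigma:|\Sigma|_1\le\eps\}.
\end{equation}
By Fatou's lemma, $\mathcal S$ is complete in $|\cdot|_0$. Let $\hat\Sigma(\omega)=\int e^{i\omega t}\Sigma(t)dt\in\mathcal A$. For $\Sigma\in\mathcal S$ and $2\theta\omega_cb\le\nu\le(1-4\theta)\omega_cb$ define
\begin{equation}\label{mu}
\mu=e_q(\hat\Sigma(0))+\nu,\qquad D(\omega)=-i\omega+E-\mu+\hat\Sigma(\omega).
\end{equation}
Let $\beta,L\ge10/a$ and $\X=(\R/\beta\Z)\times\Lambda$. On $\X$, the symbols $|x|$ and $|t|$ denote distances to the origin. Let $G$ be the inverse of $\partial_t+\pi(E)-\mu+\pi(\Sigma)$ on functions that are antiperiodic in time, with $\Sigma$ acting by convolution in $t$. At equal times we take the limit $t\uparrow0$. The modulus $|G(x,y)|$ depends only on $x-y$.

\begin{lemma}\label{prop}
If $c_0$ is small enough, then $G$ exists and
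\begin{equation}\label{Gbound}
\sum_\bx e^{4a|x|}|G(x,0)|^2\le\frac C{1+|t|},\qquad|x|\,e^{2a|x|}|G(x,0)|\le CJ .
\end{equation}
\end{lemma}

\begin{proof}
Let $H_1=E+\hat\Sigma(0)-\mu$. By Lemma \ref{landau}, $|H_1|\ge\theta\omega_cb$ and $\tau(1(|H_1|\le s))\le Cs$ for all $s>0$.

We first bound $G_\infty(t)=\int\frac{d\omega}{2\pi}e^{-i\omega t}D(\omega)^{-1}$ on $\R\times\Z^2$. Let $\zeta\in\mathbb C^3$ have components of modulus at most $2a$. Conjugation by $e^{\zeta\cdot x}$ turns $D$ into an element $D_\zeta$ with
\[
\|D_\zeta(\omega)+i\omega-H_1\|\le\eps|\omega|+Ca\le\tfrac12\big(\omega^2+(\theta\omega_cb)^2\big)^{1/2}.
\]
So $D_\zeta^{-1}$ is $(H_1-i\omega)^{-1}$ times an operator of norm at most $2$, and
\begin{equation}\label{Dbound}
\|D_\zeta^{-1}\|\le\frac C{|\omega|+b},\qquad\|D_\zeta^{-1}\|_2^2\le\frac C{(|\omega|+b)(1+|\omega|)} .
\end{equation}
By analytic continuation from imaginary $\zeta$, the transform of $D_\zeta^{-1}$ is $e^{\zeta\cdot x}G_\infty(x)$.

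For $|t|\ge1$, split the integral at $|\omega|=1/|t|$ and integrate by parts in the outer region, using $\|\partial_\omega D_\zeta^{-1}\|_2\le C|\omega|^{-3/2}$. Each piece is $O(|t|^{-1/2})$ in $\|\cdot\|_2$. For $|t|\le1$, subtract $(1-i\omega)^{-1}$, whose transform is bounded. The remainder has an integrable norm $\|\cdot\|_2$, uniformly in $b$. This gives the first bound for $G_\infty$.

Multiplication by a component of $x$ is a derivation. It turns $D_\zeta^{-1}$ into $-D_\zeta^{-1}D'D_\zeta^{-1}$ with $\|D'\|\le C$. By (\ref{alg}) and (\ref{Dbound}), each coefficient of this element has $\omega$--integral at most $CJ$. This gives the second bound for $G_\infty$.

Finally, $G(x,0)$ is the sum, with phases, of $G_\infty(\tilde x)$ over the representatives $\tilde x$ of $x$, and $\sum_{\tilde x}e^{-2a(|\tilde x|-|x|)}\le C$. So both bounds pass to $G$.
\end{proof}

\subsection{Diagrams}\label{diagrams}

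A \emph{vertex} $\xi=(x,\br,\sigma,\sigma')$ has position $x\in\X$ and two \emph{slots}, at $(x,\sigma)$ and $(x+\br,\sigma')$. We write $\int d\xi=\frac12\int dx\sum_{\br,\sigma,\sigma'}v(\br)$. Each slot has an outgoing and an incoming leg. There may also be $p$ external slots, the $i$th with its outgoing leg at a point $y_i$ and its incoming leg at a point $y_i'$. Such points include a spin, in which $G$ is diagonal.

A \emph{diagram} is a permutation of the slots that maps no slot of a vertex into the same vertex. It joins outgoing legs to incoming legs by \emph{lines}. A line from $y$ to $y'$ has the value $G(y,y')$. The value of the diagram is the sign of the permutation times the product over its lines.

A nonempty set $X$ of vertices is \emph{bad} if it spans at least $2|X|-1$ lines. Equivalently, the number of lines with exactly one end in $X$, which is always even, is $0$ or $2$. A \emph{block} is a minimal bad set together with the lines it spans. It is \emph{closed} if it has $2|X|$ lines and \emph{open} otherwise. An open block has one free incoming and one free outgoing leg. Its value is the product over its lines, times the sign of the permutation obtained by joining the free legs.

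A \emph{sparse graph} on $X$ is a pairing of all but four of the $4|X|$ legs such that each nonempty $X'\subset X$ spans at most $2|X'|-2$ lines.

\begin{lemma}\label{blocks}
\begin{enumerate}
\item If a block is split into two nonempty parts, at least three lines join them. Distinct blocks of a diagram are disjoint.
\item The free legs of an open block belong to different vertices.
\item Deleting any line of an open block, or any two lines of a closed one, leaves a sparse graph. Each sparse graph arises in a bounded number of ways.
\end{enumerate}
\end{lemma}

\begin{proof}
The two parts are not bad, so together they span at most $2|X|-4$ lines. If another block met $X$, it would split $X$ and so have three lines leaving it, which is impossible. If both free legs were at one vertex, the remaining vertices would form a bad set. Part 3 follows from minimality.
\end{proof}

Let $\gamma(\bx,\by)=-G((0,\bx),(0,\by))$. The counterterm is $K=\delta(t)K_1+K'$, where
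\begin{align}
K_1(\bx,\by)&=2\la\,\delta_{\bx\by}\sum_{\mathbf z}v(\bx-\mathbf z)\gamma(\mathbf z,\mathbf z)-\la v(\bx-\by)\gamma(\bx,\by),\\
K'(y,y')&=\sum_{s=2}^R\frac{(-\la)^s}{s!}\int d\xi_1\cdots d\xi_s\sum_X\Val(X)\,\delta(y,y_{\rm in})\,\delta(y',y_{\rm out}).\label{K}
\end{align}
The inner sum runs over the open blocks on all $s$ vertices, and $y_{\rm in},y_{\rm out}$ are the locations of the free legs.

The kernel $K'$ is bounded, by part 2 of Lemma \ref{blocks}, and it is a multiple of the identity in the spin. Gauge phases cancel at every slot, so $K$ commutes with the magnetic translations. Since $G$ is self--adjoint at each time, complex conjugation of a diagram amounts to reversing its lines and times. Hence $K$ is self--adjoint at each time.

Let $Z_n(\xi_1,\dots,\xi_n)$ be the sum of the values of the diagrams that have no bad set of at most $R$ vertices. By inclusion--exclusion and part 1 of Lemma \ref{blocks},
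\begin{equation}\label{IE}
Z_n=\sum_{\cF}(-1)^{|\cF|}\prod_{X\in\cF}\Val(X)\;\det M_\cF .
\end{equation}
Here $\cF$ runs over the families of disjoint blocks with at most $R$ vertices each. The matrix $M_\cF$ has an index for each slot outside these blocks and an index for each open block. Its rows belong to the outgoing legs not used within the blocks, and its columns to the incoming ones. Its entries are the line values, except that they vanish within a vertex and between the two free legs of one block. The signs agree because inserting a chain of $k$ slots in place of one slot changes the sign of a permutation by that of a $k$--cycle.

\section{The iteration}\label{seciter}

For $\Sigma\in\mathcal S$, let $\Phi_{\la,\nu}(\Sigma)$ be the lift of $K(G)$, restricted to $|t|\le\beta/2$. A fixed point of $\Phi_{\la,\nu}$ solves (\ref{inv}), with $\mu$ given by (\ref{mu}).

\begin{theorem}\label{iter}
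Assume (\ref{hyp}), with $c$ small enough, and let $\beta\ge10/a$.
\begin{enumerate}
\item \textbf{Invariant set.} For $\Sigma\in\mathcal S$ we have $|\Phi_{\la,\nu}(\Sigma)|_0\le C|\la|$ and $|\Phi_{\la,\nu}(\Sigma)|_1\le C|\la|J$.
\item \textbf{Bounds in the weak norm.} For $\Sigma,\Sigma'\in\mathcal S$ and $|\la'|\le|\la|$,
\[
|\Phi_{\la,\nu}(\Sigma)-\Phi_{\la',\nu'}(\Sigma')|_0\le C|\la|J\big(|\Sigma-\Sigma'|_0+|\nu-\nu'|\big)+C|\la-\la'| .
\]
\item \textbf{Solution of the inversion equation.} $\Phi_{\la,\nu}$ has a unique fixed point in $\mathcal S$. Its chemical potential $\mu_\beta(\la,\nu)$ satisfies $\mu_\beta(0,\nu)=e_q(0)+\nu$ and, for $|\la'|\le|\la|$,
\begin{equation}\label{mulip}
|\mu_\beta(\la,\nu)-\mu_\beta(\la',\nu')-(\nu-\nu')|\le\theta|\nu-\nu'|+C|\la-\la'| .
\end{equation}
\item \textbf{Decay of correlations.} In the Gibbs state of $H-\mu_\beta(\la,\nu)N$ at inverse temperature $\beta$, every truncated time--ordered $2p$--point function is bounded by $C_{p,b}\,e^{-ad/6}$. Here $d$ is the diameter in $\X$ of the set of its arguments.
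\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $L$ and $\phi$. By (\ref{mulip}), $\mu_\beta$ converges uniformly, along some sequence $\beta\to\infty$, to a function $\mu(\la,\nu)$ that also obeys (\ref{mulip}). As $\nu$ varies, $\mu(\la,\nu)$ covers an interval of length at least $(1-\theta)(1-6\theta)\omega_cb\ge(1-\eta)\omega_cb$. The location of this interval follows from (\ref{mulip}) and Lemma \ref{landau}.

We pass from decay in imaginary time to a gap as in \cite{DS}. Any operators $O,O'$ on Fock space are linear combinations of normal ordered monomials. Expanding into truncated functions and using part 4, we get
\begin{equation}\label{clust}
|\langle O(t)O'\rangle-\langle O\rangle\langle O'\rangle|\le C_{O,O',b}\,e^{-at/6},\qquad0<t\le\beta/2 .
\end{equation}
Along a subsequence, the Gibbs states converge to a density matrix supported in the ground space of $H-\mu N$. The limit obeys (\ref{clust}) for all $t>0$. Let $\psi$ be an eigenvector of this density matrix with weight $w>0$. Let $\psi'\perp\psi$ be an eigenvector of $H-\mu N$ with excitation energy $\Delta\ge0$. For $O=|\psi\rangle\langle\psi'|$ and $O'=O^*$, the left side of (\ref{clust}) is $we^{-t\Delta}$. Hence $\Delta\ge a/6$, so the ground state is simple and gapped.

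The ground state therefore depends continuously on $(\la,\nu)$, and its particle number equals that at $\la=0$. This number is $2\Tr\pi(P)$, where $P=1(E<e_q(0)+\nu)$. The coefficients of $P$ decay exponentially, because of the gap. The trace $\Tr\pi(P)=L^2\sum_{\mathbf n}P(L\mathbf n)e^{iL\phi\cdot\mathbf n}$ is an integer and is continuous in $\phi$. So it equals its mean, $L^2\tau(P)=qbL^2/2\pi$.

In the sector with this particle number, the ground state is thus simple for every twist and every coupling between $0$ and $\la$. Its Chern number does not depend on the coupling. At $\la=0$ it is twice the Chern number of $P$ \cite{TKNN,NTW}. By St\v reda's formula \cite{St,BES}, the Chern number of a gap projection is $2\pi\,d\tau(P)/db$, and by Lemma \ref{landau} this equals $q$.
\end{proof}

Theorem \ref{iter} rests on two estimates in which the magnetic field plays no role. Let $h\ge0$ be an even function on $\X$ with
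\begin{equation}\label{h}
\sum_\bx h(t,\bx)^2\le g(t)^2,\qquad g(t)=(1+|t|)^{-1/2}e^{-a|t|}.
\end{equation}
Then $h\le1$ and $\int h^2\le CJ$. For a set $X$ of vertices, let $\Psi(X)$ be the sum, over the sparse graphs on $X$, of the product of $h(x_i-x_j)$ over the lines. For a single vertex $\Psi=1$. Put $\delta=(a/2)^3$.

\begin{theorem}\label{scales}
\begin{enumerate}
\item For $s\le R$,
\[
\int\Psi(\{1,\dots,s\})\,dx_2\cdots dx_s\le s!\,(CJ)^{s-1}.
\]
\item Form $Z_n$ with arbitrary line values. Suppose that lines between vertices $i$ and $j$ are bounded by $h(x_i-x_j)$, and lines with an external end by $(\delta/4p)^{1/2}$. Then, for each region $Y\subset\X$,
\[
\frac1{n!}\int_{x_1,\dots,x_n\in Y}|Z_n|\,|d\xi_1|\cdots|d\xi_n|\le C_p\,(n+1)^{p/2}(CJ)^n\,e^{\delta\,{\rm vol}\,Y}.
\]
\end{enumerate}
\end{theorem}

Theorem \ref{scales} is proved in the next section.

\begin{proof}[Proof of parts 1--3 of Theorem \ref{iter}]
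Sum $e^{a|x|}|G(\pm x+\br,0)|$ over both signs and over the finitely many relative offsets $\br$ of two slots, and divide by a large constant. By Lemma \ref{prop}, the resulting $h$ obeys (\ref{h}) and $(1+|x|)h(x)\le CJ$. Every line between vertices at $x_i$ and $x_j$ is bounded by
\begin{equation}\label{line}
Ce^{-a|x_i-x_j|}h(x_i-x_j).
\end{equation}

The contribution of $K_1$ to either norm is at most $C|\la|$. In a term of order $s$ in (\ref{K}), bound one line by its supremum. What remains is a sparse graph, so by Theorem \ref{scales} the contribution to $|\cdot|_0$ is at most $C|\la|(C|\la|J)^{s-1}$.

For $|\cdot|_1$, let $x$ be the separation of the free legs, and $x_\ell$ that of the two vertices of a line $\ell$. By Lemma \ref{blocks} and Menger's theorem, two paths without a common line join the vertices that carry the free legs. (This is the property behind the overlapping loops of \cite{FST}.) Hence
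\[
(1+|x|)e^{2a|x|}\le C\sum_\ell(1+|x_\ell|)\prod_{\ell'}e^{a|x_{\ell'}|}.
\]
The exponentials are absorbed by (\ref{line}). The line $\ell$ is bounded by $CJ$, and the other lines form a sparse graph. The contribution is at most $(C|\la|J)^s$. Summing over $s$ proves part 1.

By the resolvent identity, the Cauchy--Schwarz inequality and part 2 of Lemma \ref{landau},
\[
\sup|G-G'|\le CJ\big(|\Sigma-\Sigma'|_0+|\nu-\nu'|\big),
\]
because the rows and columns of $G$ and $G'$ have squared $L^2$ norm at most $CJ$. Write the difference of two products of lines as a sum of terms in which one line is $G-G'$, and bound that line by its supremum. With an $h$ that dominates both propagators, the argument for $|\cdot|_0$ bounds the change of $\Phi$ by $C|\la|\sup|G-G'|$. The same argument bounds the $\la$--derivative by $C$. This proves part 2.

If $|\la|J$ is small, $\Phi_{\la,\nu}$ maps $\mathcal S$ to itself and is a contraction in $|\cdot|_0$. So it has a unique fixed point. Two such fixed points differ by at most $C|\la|J|\nu-\nu'|+C|\la-\la'|$, and (\ref{mulip}) follows from Lemma \ref{landau}.
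\end{proof}

\begin{proof}[Proof of part 4 of Theorem \ref{iter}]
Let $G$ be the propagator of the fixed point. Keep it fixed, and put $Z(z)=\sum_n\frac{(-z)^n}{n!}\int Z_n$. By Theorem \ref{scales} and a rescaling of the legs, this series converges for $|z|J\le c$. Let $Z^0(z)$ be the same series without external slots.

\medskip\noindent
\emph{Identification of the model.} Insert (\ref{IE}). The closed blocks exponentiate to a factor $e^{-\Omega(z)}$, where $\Omega$ is a polynomial that does not depend on the external points. The open blocks sum to $K'$, with $z$ in place of $\la$. So, as power series in $z$,
\begin{equation}\label{double}
Z(z)=e^{-\Omega(z)}\sum_{n,k}\frac{(-z)^n}{n!}\frac{(-1)^k}{k!}\int d\xi_1\cdots d\xi_n\int\prod_{l=1}^kK'(w_l,w_l')\,dw_l\,dw_l'\;\det M,
\end{equation}
where the $l$th additional index of $M$ has its row at $w_l'$ and its column at $w_l$.

At fixed $\beta$ and $L$, the determinant grows at most exponentially with its size. Indeed, $M$ is a sum of three matrices whose minors all have this property. The first is built from $(\partial_t+1)^{-1}$, and its minors are time--ordered expectations of products of bounded operators. The second is built from $G-(\partial_t+1)^{-1}$, whose Fourier coefficients are summable, so Gram's inequality applies. The third removes the excluded entries and is block diagonal. Hence the right side of (\ref{double}) is entire, and the identity holds at $z=\la$.

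Now sum over $k$. Cycles consisting of additional indices only have length at least two, and they produce the regularized determinant $\det_2(1-K'G)$. Chains of additional indices replace $G$ by
\[
\mathcal C=G+GK'G+\dots=(G^{-1}-K')^{-1},
\]
and they replace the zero entries within a vertex by $\mathcal C-G$. This holds for small multiples of $K'$. It extends to $K'$ by analytic continuation, because $K'G$ is Hilbert--Schmidt and because, by (\ref{inv}),
\[
G^{-1}-K'=\partial_t+\pi(E)-\mu+K_1
\]
is invertible. For the same reason $\det_2(1-K'G)\ne0$. What is left is the Dyson series for
\[
H-\mu N=c^*(\pi(E)-\mu+K_1)c+\la:\!\mathcal V\!:+\,{\rm const},
\]
where the Wick ordering is taken with respect to $\gamma$. Therefore
\[
\Big\langle T\prod_ic(y_i)c^*(y_i')\Big\rangle=Z(\la)/Z^0(\la).
\]

\medskip\noindent
\emph{Decay.} Attach a Grassmann source to each of the $2p$ external points. Let $\mathcal Z$ be the generating function of the series $Z(\la)$ for all subcollections of these points. The truncated function is the top coefficient of $\log\mathcal Z$. Give the even part of the Grassmann algebra the $\ell^1$ norm in which each source has weight $\varrho$. It is a commutative Banach algebra.

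Divide $\X$ into boxes with sides between $1/a$ and $2/a$. For a set $Y$ of boxes, define $\mathcal Z(Y;s)$ by restricting vertex positions and sources to $Y$, and multiplying each line between distinct boxes $B,B'$ by $s_{BB'}$. The ends of a line are assigned to boxes by the positions of its vertices or external points. Blocks are connected, so $\mathcal Z(Y;s)$ factorizes when $s$ vanishes between two parts of $Y$. The forest formula \cite{BrK,AR} then writes $\mathcal Z$ as the sum, over all partitions of the set of boxes, of the product over the parts $Y$ of
\[
\rho(Y)=\sum_T\int_{[0,1]^T}d\mathbf u\;\Big(\prod_{\{B,B'\}\in T}\frac{\partial}{\partial s_{BB'}}\Big)\mathcal Z(Y;s^T(\mathbf u)).
\]
Here $T$ runs over the trees on $Y$, and $s^T_{BB'}(\mathbf u)$ is the minimum of $\mathbf u$ along the path from $B$ to $B'$.

Let $A_0$ be large. If $|s_{BB'}|\le1+A_0e^{a\dist(B,B')}$, the lines between vertices are bounded by $CA_0h$, by (\ref{line}). Choose $|\la|J$ small depending on $A_0$, and then $\varrho$ small depending also on $p$ and $b$. Theorem \ref{scales} gives $\|\mathcal Z(Y;s)-1\|\le e^{|Y|-4}$. By Cauchy's estimate, the activities $\tilde\rho(Y)=\rho(Y)-1_{|Y|=1}$ obey
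\[
\|\tilde\rho(Y)\|\le e^{|Y|-4}\sum_T\prod_{\{B,B'\}\in T}A_0^{-1}e^{-a\dist(B,B')}.
\]
Let $l(Y)$ be the least total length of a tree on $Y$. Since $\sum_{B'}e^{-a\dist(B,B')/2}\le C$, there is an absolute choice of $A_0$ for which
\[
\sum_{Y\ni B}\|\tilde\rho(Y)\|\,e^{2|Y|+al(Y)/6}\le1 .
\]
This is the condition of Koteck\'y and Preiss \cite{KP}. Their theorem says that the cluster expansion of $\log\mathcal Z$ converges absolutely, and that the clusters meeting a given box have total weight at most $1$, even after each polymer is multiplied by $e^{|Y|+al(Y)/6}$. It applies here because the series is dominated termwise by the scalar series with activities $-\|\tilde\rho(Y)\|$. A cluster that contains all the external points has $\sum_Y(6|Y|/a+l(Y))\ge d$. So the top coefficient is at most $\varrho^{-2p}e^{-ad/6}$.
\end{proof}

\section{Bounds with scales -- proof of Theorem \ref{scales}}

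\subsection{Proof of part 1}

The counting that follows is in the spirit of \cite{CR}. By the theorem of Nash-Williams \cite{NW}, a graph in which each nonempty set $X'$ spans at most $2|X'|-2$ lines is a union of two forests. So a sparse graph is a disjoint union of two spanning trees. At fixed times, apply the Cauchy--Schwarz inequality to these trees. By (\ref{h}), the sum over the spatial positions is at most $\prod_\ell g(t_\ell)$, where $t_\ell$ is the time difference along the line $\ell$.

Give each line as its scale the least integer $j\ge0$ with $|t_\ell|\le2^j$. Then $g(t_\ell)\le C2^{-j/2}\chi_j$, with $\chi_j=e^{-a2^{j-1}}$. Call the connected components formed by the lines of scale at most $j$ the \emph{$j$--clusters}. The $(-1)$--clusters are the vertices. Let $k_j$ be the number of lines of scale $j$, and let $n_j$ be the decrease in the number of clusters from $j-1$ to $j$.

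The \emph{deficit} of a $j$--cluster $X'$ is $2|X'|-2$ minus the number of its lines of scale at most $j$. It is nonnegative. A cluster of deficit $f$ has $4+2f$ legs that are not yet used. The total deficit at scale $j$ is
\[
F_j=\sum_{i\le j}(2n_i-k_i),
\]
and it vanishes from the largest scale of a line onwards. Put $F=\sum_jF_j$.

Integrate the times along a spanning tree that has $n_j$ lines of scale $j$. A graph with given scales contributes at most
\begin{equation}\label{one}
C^s\prod_j2^{j(n_j-k_j/2)}\chi_j^{n_j}=C^s\,2^{-F/2}\prod_j\chi_j^{n_j}.
\end{equation}

Next we count the graphs with scales that have given numbers $n_j,k_j$. For $j$ up to the largest scale, put $m_j=\sum_{i\ge j}2^{-(i-j)/8}k_i>0$. Then
\[
k_j\le m_j\le2s,\qquad\sum_jm_j\le Cs,\qquad m_{j+1}\le2^{1/8}m_j .
\]
Add the lines in order of increasing scale. A $(j-1)$--cluster of deficit zero cannot receive both ends of a new line. So it can receive a line of scale $j$ only if it merges with another cluster, and at most $2n_j$ clusters merge. For $0<u\le1$ we have $\sum_{i\le2n_j}\binom si\le u^{-2n_j}(1+u)^s$. Taking $u=m_j/2s$, the merging clusters of deficit zero can be chosen in at most $(2s/m_j)^{2n_j}e^{m_j}$ ways.

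These clusters and those of positive deficit have at most $8n_j+6F_{j-1}$ unused legs. We can choose $2k_j$ of them in at most $C^{k_j}2^{(8n_j+6F_{j-1})/48}$ ways, and pair them in at most $(2m_j)^{k_j}$ ways. Moreover
\[
\prod_jm_j^{k_j-2n_j}=\prod_jm_j^{F_{j-1}-F_j}=\prod_{j:F_j>0}(m_{j+1}/m_j)^{F_j}\le2^{F/8}.
\]
So the number of graphs is at most $C^ss^{2s-2}2^{F/4}$.

It remains to sum $2^{-F/4}\prod_j\chi_j^{n_j}$. Fix the $n_j$, and list each $j$ with multiplicity $2n_j$, in increasing order. The increasing list of the scales of the lines is obtained from this list by $2s-2$ nonnegative shifts whose sum is $F$. So the sum over the $k_j$ of $2^{-F/4}$ is at most $C^s$. Let $J'=\lceil\log_2(1/a)\rceil$. Since $\sum_{j>J'}\chi_j\le C$ and $\sum_jn_j=s-1$, the sum over the $n_j$ is at most $C^s\binom{s-1+J'}{s-1}$. With (\ref{one}), the total is at most
\[
C^ss^{2s-2}\frac{(s+J')^{s-1}}{(s-1)!}\le s!\,(CJ)^{s-1}
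\]
for $2\le s\le R$. The case $s=1$ is trivial. \qed

\subsection{Proof of part 2}

We fix the $n$ vertices and bound $Z_n$ pointwise. The scales are now chosen to fit the given positions.

\subsubsection*{Graphical tools}

Form a weighted graph on $\{0,1,\dots,n\}$, with $w_{ij}=h(x_i-x_j)^2$ and $w_{0i}=\delta$ for $i,j\ge1$. All external legs are regarded as attached to $0$.

Following \cite{BK}, call a set \emph{$u$--strong} if every split of it into two nonempty parts is crossed by a total weight of at least $u$. The union of two intersecting $u$--strong sets is $u$--strong. So the maximal $u$--strong sets form a partition $P_u$, which becomes coarser as $u$ decreases. Let $\kappa_{ij}$ be the largest $u$ for which $i$ and $j$ are in one class of $P_u$. Then $w_{ij}\le\kappa_{ij}$ and $\delta\le\kappa_{ij}<u_*$, where $u_*=n+1$. Put $\kappa_{00}=u_*$.

A class that does not contain $0$ is \emph{small} if it has at most $R$ vertices, and \emph{large} otherwise. Let $l_u$ be the number of large classes of $P_u$.

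For a partition $\cX$ of $\{1,\dots,n\}$, let $P_u\vee\cX$ be the finest partition coarser than both. Let $c_u$ be the number of its classes that do not contain $0$. Contract each part of $\cX$ to a point, and let $\Tree(\cX)$ be the sum, over the spanning trees of the resulting graph, of the product of the weights.

\begin{lemma}\label{strength}
\begin{gather}
\sum_{i<j}w_{ij}/\kappa_{ij}\le n,\label{s1}\\
\Tree(\cX)\ge2^{-n}u_*^{|\cX|}\exp\Big(-\int_0^{u_*}c_u\frac{du}u\Big),\label{s2}\\
\int_0^{u_*}l_u\frac{du}u\le Cn.\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
The bound (\ref{s1}) is from \cite{BK}. We show by induction that the sum over the pairs in a set $U$ is at most $|U|-1$. If a minimal cut of $U$ has weight $u$, then $U$ is $u$--strong, so the cut contributes at most $1$. The two sides contribute at most $|U|-2$.

A $u$--strong graph with $k$ vertices has tree sum at least $(u/2)^{k-1}$; compare \cite{OT}. Indeed, $k-1$ times its tree sum is the sum over all edges of the weight times the tree sum of the contracted graph. Contraction preserves $u$--strength, and the total weight is at least $ku/2$, so induction applies.

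Now let $u$ decrease from $u_*$. Whenever $k$ classes of $P_u\vee\cX$ merge into one, the graph on these $k$ contracted classes is $u$--strong, because every split of it splits a class of $P_u$. Choosing a spanning tree at each merger produces distinct spanning trees of the whole contracted graph. This gives (\ref{s2}).

For $u\le\delta$ there is only one class, and $l_u=0$. Since $w_{ij}\le1$, a large class of $P_u$ has more than $u$ vertices. So $l_u\le n/\max(R,u)$, and the integral in (\ref{s3}) is at most $\frac nR(1+\log(R/\delta))\le Cn$.
\end{proof}

The last step is the reason for taking $R$ of order $\log(1/b)$.

\subsubsection*{A cancellation}

Expand the determinants in (\ref{IE}). This gives a sum of $(-1)^{|\cF|}\Val(\Gamma)$ over pairs $(\Gamma,\cF)$, where $\Gamma$ is a diagram and $\cF$ is a set of its blocks with at most $R$ vertices.

Let $\mathcal L$ be the family of all small classes of all $P_u$. Any two of its members are nested or disjoint, so $|\mathcal L|\le2n$. For $Q\in\mathcal L$ put
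\[
Q_\cF=Q\setminus\bigcup\{X\in\cF:X\not\subset Q\}.
\]
Call $(\Gamma,\cF)$ \emph{admissible} if no $Q_\cF$ is bad in $\Gamma$.

\begin{lemma}
The pairs that are not admissible sum to zero.
\end{lemma}

\begin{proof}
Order $\mathcal L$ by decreasing size, and let $Q$ be the first member for which $Q_\cF$ is bad. Then $Q_\cF$ contains a block. Let $X$ be the first such block in some fixed order of the subsets of vertices. Add $X$ to $\cF$ if it is absent, and remove it if it is present. Since $X\subset Q$, this does not change $Q_\cF$. Each earlier member $Q'$ contains $Q$ or is disjoint from it, so $Q'_\cF$ does not change either. We have defined an involution that reverses the sign.
\end{proof}

So in (\ref{IE}) we may replace $\det M_\cF$ by the sum $\det'M_\cF$ of its admissible monomials. The set $Q_\cF$ cuts no block of $\cF$. If it is nonempty, it is therefore bad exactly when $0$ or $2$ lines of the determinant have one end in it. Multiply the corresponding entries by a variable $z$ on the unit circle. Removing the Taylor coefficients of orders $0$ and $2$ increases a supremum by at most a factor $3$. We do this for each $Q$ and then use Hadamard's inequality. For every matrix $M$ of this shape,
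\begin{equation}\label{had}
|{\det}'M|\le9^n\sup_{|M'_\ell|\le|M_\ell|}|\det M'|\le9^n\exp\Big(\tfrac12\sum_\ell|M_\ell|^2\Big),
\end{equation}
where $\ell$ runs over the entries.

\subsubsection*{Power counting}

Fix $\cF$. Let $\cX$ be the partition into the blocks of $\cF$ and the remaining single vertices. For $X\in\cF$ let $\kappa_X$ be the least $\kappa_{ij}$ with $i,j\in X$. Thus $P_u$ cuts $X$ exactly when $\kappa_X<u$. Put $r_X=1$ if $X$ is open and $r_X=2$ if it is closed. Let $r_u$ be the sum of $r_X$ over the blocks cut by $P_u$.

\begin{lemma}\label{count}
In an admissible monomial, at least $2(c_u-l_u)-r_u$ lines of the determinant join different classes of $P_u$.
\end{lemma}

\begin{proof}
Call such lines crossing. Let $U$ be a class of $P_u\vee\cX$ that is a union of small classes. There are at least $c_u-l_u$ of these. Let $m$ be the number of ends of crossing lines in $U$, and let $r$ be the contribution of $U$ to $r_u$. It suffices to show that $m/2+r\ge2$. Note that $m$ is even, because $U$ contains an even number of legs of the determinant.

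If $r\ge2$ there is nothing to prove. If $r=0$, then $U$ is a single class $Q$ and $Q_\cF=Q$. It is not bad, so $m\ge4$.

If $r=1$, exactly one block $X$ in $U$ is cut, and it is open. Suppose that $m=0$. Then each class of $P_u$ in $U$ contains an even number of legs of the determinant, so both free legs of $X$ lie in one class $Q$. They cannot be joined to each other, so they are joined to $Q\setminus X=Q_\cF$. This set is then nonempty, and only these two lines leave it. That contradicts admissibility. Hence $m\ge2$.
\end{proof}

For an entry $\ell$ of $M_\cF$ with ends at $i$ and $j$, put $\kappa_\ell=\kappa_{ij}$ and $\tilde M_\ell=(M_\cF)_\ell/\sqrt{\kappa_\ell}$. At most $8$ entries belong to a pair $i,j\ge1$, and at most $4p$ to a pair $0,i$. By (\ref{s1}),
\[
\sum_\ell|\tilde M_\ell|^2\le8n+C_p .
\]
Let $u_*=u_0>u_1>\dots$ be the values taken by $\kappa$, and define
\[
M_\ell(\zeta)=\sqrt{u_*}\;\tilde M_\ell\prod_{k\ge1:\ \kappa_\ell\le u_k}\zeta_k .
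\]
At $\zeta_k=\sqrt{u_k/u_{k-1}}$ this is $M_\cF$. On the unit polydisc, $\det'M(\zeta)$ is bounded by means of (\ref{had}) and homogeneity. By Lemma \ref{count}, it vanishes in $\zeta_k$ to order at least $2(c_u-l_u)-r_u$, where $u_k<u\le u_{k-1}$. The size of the matrix is $2|\cX|+p-\sum_Xr_X$. The Schwarz lemma, applied in each variable, therefore gives
\begin{align}
|{\det}'M_\cF|\prod_{X\in\cF}\kappa_X^{r_X/2}
&\le C_pC^n\,u_*^{|\cX|+p/2}\exp\Big(-\int_0^{u_*}(c_u-l_u)\frac{du}u\Big)\nonumber\\
&\le C_pC^n\,u_*^{p/2}\Tree(\cX).\label{det}
\end{align}
In the last step we used (\ref{s2}) and (\ref{s3}).

The blocks supply the factors $\kappa_X^{r_X/2}$. For $u$ slightly above $\kappa_X$, the partition $P_u$ cuts $X$. So, by Lemma \ref{blocks}, at least three lines of $X$ have $w_{ij}\le\kappa_{ij}=\kappa_X$. Bound $r_X$ of them by $\sqrt{\kappa_X}$. The others form a sparse graph. Summing (\ref{det}) over $\cF$, we obtain
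\begin{equation}\label{point}
|Z_n|\le C_pC^n(n+1)^{p/2}\sum_{\cX}\Tree(\cX)\prod_{X\in\cX}\Psi(X),
\end{equation}
where all parts of $\cX$ have at most $R$ vertices.

\subsubsection*{The integration}

Let the parts of $\cX$ have sizes $s_1,\dots,s_k$. Integrate each tree in (\ref{point}) from its leaves towards $0$. By part 1, the $i$th part contributes $s_i!(CJ)^{s_i-1}$. An edge between two parts contributes $CJs_is_j$, and an edge to $0$ contributes $s_i\,\delta\,{\rm vol}\,Y$. By the weighted form of Cayley's formula, the sum over trees of the edge factors is at most $(\delta\,{\rm vol}\,Y+CJn)^k\prod_is_i$. Hence $1/n!$ times the integral of the sum in (\ref{point}) is at most
\[
(CJ)^n\sum_k\frac{(\delta\,{\rm vol}\,Y+n)^k}{k!}\sum_{s_1+\dots+s_k=n}\prod_is_i\le(4eCJ)^n\,e^{\delta\,{\rm vol}\,Y}.
\]
The sums over offsets and spins cost another factor $C^n$. \qed

\section{Discussion}\label{disc}

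The shape of the Fermi curve enters only through Lemma \ref{landau}. The rest of the proof uses two consequences of that lemma: a gap of order $b$ that follows the self--energy, and a bounded density of states on scales above $b$. In \cite{FST} the invariant set has to control two derivatives of the dispersion relation, which is why convexity is needed there. Here one derivative suffices, and the third line across every cut of a block pays for it.

The condition $|\la|\log(1/b)\le c$ says that $\la\int|G|^2$ is small. We expect it to be optimal, up to the constant, for a theorem that allows both signs of $\la$. For an attractive interaction and a symmetric Fermi curve, BCS theory predicts superconductivity in fields below $e^{-C/|\la|}$. We do not prove this, and we do not determine the best constant. For repulsive interactions the gaps should persist to still smaller fields. A proof would have to use the sign of $\la$, which Hadamard's inequality ignores.

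Theorem \ref{main} concerns filled levels in a clean system with an interaction of finite range. It says nothing about the short intervals of $\mu$ in which a level is partly filled, about the unscreened Coulomb interaction, or about disorder strong enough to close the gaps.

\appendix
\section{Proof of Lemma \ref{landau}}\label{app}

We compare $E+S$ with an operator that has a single well, as is done for smooth symbols in \cite{HS}. Let $\Op$ be the Weyl quantization on $L^2(\R)$, with the $\bk$--plane as phase space and Planck constant $b$. The map $W_\br\mapsto\Op(e^{-i\bk\cdot\br})$ is a faithful representation of $\mathcal A$, and we work in it. We use the standard semiclassical calculus \cite{DiS,Zw}: composition, $L^2$ boundedness, the functional calculus and Egorov's theorem. In the Weyl quantization, the last two give the expected symbol up to $O(b^2)$.

Conjugation by $W_\br$ translates a symbol by a vector of length $O(b|\br|)$. So, if $f$ and its derivatives are bounded,
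\begin{equation}\label{comm}
\|[S,\Op(f)]\|\le C_f\,\eps b .
\end{equation}
For $g\in2\pi\Z^2$, let $T_g$ be the unitary that translates phase space by $g$. It commutes with $\mathcal A$. For a Schwartz symbol $f$,
\begin{equation}\label{col}
\sum_g\|\Op(f)T_g^*\psi\|^2\le C_f\|\psi\|^2,
\end{equation}
because $\sum_gT_g\Op(f)^*\Op(f)T_g^*$ has a bounded smooth periodic symbol. The constant does not change when $f$ is translated.

\subsubsection*{The comparison operator}

Let $\mathcal R_l$ be the component of $\{|\hat E|\le le_*\}$ that contains $\partial\mathcal I$. Choose $e_*$ so small that $\mathcal R_7$ is a ring of regular level curves, on which $2\pi/A'\ge(1-\theta/2)\omega_c$. Choose a smooth function $F$, affine at infinity, with $F'\ge(1-\theta)\omega_c$ and $F(A(e)/2\pi)=e$ for $|e|\le6e_*$.

Action--angle variables map a round annulus onto $\mathcal R_7$, preserving both the area form and the enclosed areas. By isotopy extension and Moser's argument, their restriction to $\mathcal R_6$ extends to the time one map $\varkappa$ of a compactly supported Hamiltonian flow. So the function $\tilde E$ defined by $\tilde E(\varkappa(\bk))=F((k_1^2+k_2^2)/2)$ agrees with $\hat E$ on $\mathcal R_6$.

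Conjugate the harmonic oscillator $\Op((k_1^2+k_2^2)/2)$ by the quantization of this flow, and call the result $I$. Its eigenvalues are $b(j-\frac12)$, $j\ge1$, and $F(I)$ has symbol $\tilde E+O(b^2)$.

Take smooth cutoffs $0\le\chi,\chi_1\le1$, with $\chi=1$ on $\mathcal R_3$ and supported inside $\mathcal R_4$, and with $\chi_1=1$ on $\mathcal R_4$ and supported inside $\mathcal R_5$. Put $X=\Op(\chi)$, $X_1=\Op(\chi_1)$ and
\[
\tilde H=F(I)+X_1SX_1 .
\]
Let $e_j(S)$ be the eigenvalues of $\tilde H$. Part 2 of the lemma holds if $\eps$ and $b$ are small.

\subsubsection*{The spacing}

Let $V$ be the isometry that maps the $j$th eigenvector of $I$ to the next one, with the phases of the Hermite functions. Then
\[
V^*F(I)V=F(I+b)\ge F(I)+(1-\theta)\omega_cb .
\]
Let $f\in C_c^\infty(0,\infty)$ equal $1$ on the actions that occur in $\mathcal R_6$. The operator $U=Vf(I)$ is the conjugated raising operator times a smooth function of $I$. So it is pseudodifferential, with a bounded symbol. Next to $X_1$, on either side, $V$ may be replaced by $U$ with an error $O(b^\infty)$. Since $[X_1,U]=O(b)$, (\ref{comm}) gives $\|[X_1SX_1,V]\|\le C\eps b$. For small $\eps$, therefore,
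\[
V^*\tilde HV\ge\tilde H+(1-2\theta)\omega_cb .
\]
The left side is unitarily equivalent to the compression of $\tilde H$ to a subspace of codimension one. By the min--max principle, its $j$th eigenvalue is at most $e_{j+1}(S)$. This proves part 1.

\subsubsection*{The location of the spectrum}

Let $e$ be in the spectrum of $E+S$, with $|e|\le2e_*$. Take a unit vector $\psi$ with $\|(E+S-e)\psi\|\le b^2$. Let $f$ be smooth and periodic, and zero where $|\hat E|\le3e_*$. Put $\psi'=\Op(f)\psi$. By (\ref{comm}), $(E+S-e)\psi'=O(b)$. Since $|\hat E-e|\ge e_*$ on the support of $f$, a parametrix gives $\|\psi'\|\le C\eps\|\psi'\|+C_fb$. Thus
\begin{equation}\label{ell}
\|\Op(f)\psi\|\le C_fb .
\end{equation}
Put $\psi_g=XT_g^*\psi$. Applying (\ref{ell}) to $1$ minus the periodization of $\chi^2$, we get $\sum_g\|\psi_g\|^2=1+O(b)$. Furthermore
\[
\tilde HX-X(E+S)=b\Op(f_1)+X_1[S,X]+O(b^2),
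\]
where $f_1$ is a constant multiple of the Poisson bracket of $\hat E$ and $\chi$. Apply this to $T_g^*\psi$ and take the $\ell^2$ norm in $g$.

The remainder consists of operators with Schwartz symbols of order $b^2$, multiplied by bounded operators on the left or by $S$ on the right. By (\ref{col}) it contributes $O(b^2)$. Up to a Schwartz symbol of order $b$, $\Op(f_1)$ is $X_1$ times the quantization of the periodization of $f_1$. So the first term contributes $O(b^2)$, by (\ref{ell}). The commutator $[W_\br,X]$ is $\Op(\chi(\cdot+\by)-\chi)W_\br$ with $|\by|\le Cb|\br|$. Writing the difference as an integral of $\by\cdot\nabla\chi$ and using (\ref{col}), we see that the second term contributes $O(\eps b)$. Hence
\[
\sum_g\|(\tilde H-e)\psi_g\|^2\le C(\eps b+b^2)^2\sum_g\|\psi_g\|^2 .
\]
For small $\eps$ and $b$, it follows that $|e-e_j(S)|<\theta\omega_cb$ for some $j$. This is the first claim of part 3.

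\subsubsection*{The number of states}

Let $E'$ be the element of $\mathcal A$ whose periodic symbol equals $\tilde E$ on $\mathcal I\cup\mathcal R_6$, and equals $\hat E$ outside the translates of this set. The preceding step applies to every convex combination of $E$ and $E'$, with the same $\tilde H$.

Let $e$ be as in part 3. Deform $S$ linearly to $0$. By parts 1 and 2, we can move $e$ continuously within $[-2e_*,2e_*]$ so that it stays at distance at least $\theta\omega_cb$ from all $e_j$. Then deform $E$ to $E'$. The spectral projection below $e$ varies continuously in norm, so its trace is constant. It remains to compute $\tau(P)$ for $P=1(E'<e)$, when $n$ eigenvalues of $F(I)$ lie below $e$.

Take $\chi_2=1$ on $\{\tilde E\le4e_*\}$, supported in $\{\tilde E<5e_*\}$. Define
\[
\cJ:\bigoplus_gL^2(\R)\to L^2(\R),\qquad\cJ(\psi_g)_g=\sum_gT_g\Op(\chi_2)\psi_g .
\]
It is bounded, by (\ref{col}). Let $H'=\bigoplus_gF(I)$ and $P'=1(H'<e)$. The projections $P$ and $P'$ are unchanged by smooth functions of $E'$ and $H'$ that equal $1$ below $2e_*$ and vanish above $3e_*$. These functions are pseudodifferential, and they live where $\chi_2$, or one of its translates, equals $1$. There the two symbols agree up to $O(b^2)$. So each of
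\[
(\cJ^*\cJ-1)P',\quad(\cJ\cJ^*-1)P,\quad(E'\cJ-\cJ H')P',\quad P(E'\cJ-\cJ H')
\]
is $O(b^2)$.

If $H_1\ge e'+d$ and $H_2\le e'$, then $\|Y\|\le\|H_1Y-YH_2\|/d$. Since $e$ is at distance at least $\theta\omega_cb$ from the spectrum of $H'$, this shows that $(1-P)\cJ P'$ and $P\cJ(1-P')$ are $O(b)$. So $P\cJ P'$ is invertible from the range of $P'$ to the range of $P$.

This map intertwines the $T_g$ with the shifts of the direct sum, taken with the phases of the projective representation $T$. So does the unitary in its polar decomposition. Hence the range of $P$ has an orthonormal basis of the form $T_g\varphi_j$, with $g\in2\pi\Z^2$ and $1\le j\le n$.

Finally, take $f\in C_c^\infty(\R^2)$ whose translates under $2\pi\Z^2$ sum to $1$. Then $\Tr(\Op(f)W_\br)=\frac{2\pi}b\delta_{\br,0}$, and therefore
\[
\frac{2\pi}b\,\tau(P)=\Tr(\Op(f)P)=\sum_{j=1}^n\sum_g\langle\varphi_j,T_g^*\Op(f)T_g\varphi_j\rangle=n .
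\]
This completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{AR} A.\ Abdesselam and V.\ Rivasseau, in \textsl{Constructive Physics}, Lecture Notes in Physics \textbf{446}, Springer, 1995.
\bibitem{AS} J.\ E.\ Avron and R.\ Seiler, \textsl{Phys.\ Rev.\ Lett.} \textbf{54} (1985) 259.
\bibitem{BBDF} S.\ Bachmann, A.\ Bols, W.\ De Roeck, and M.\ Fraas, \textsl{Ann.\ Henri Poincar\'e} \textbf{19} (2018) 695.
\bibitem{BES} J.\ Bellissard, A.\ van Elst, and H.\ Schulz-Baldes, \textsl{J.\ Math.\ Phys.} \textbf{35} (1994) 5373.
\bibitem{BK} A.\ Bencz\'ur and D.\ Karger, \textsl{SIAM J.\ Comput.} \textbf{44} (2015) 290.
\bibitem{BGM} G.\ Benfatto, A.\ Giuliani, and V.\ Mastropietro, \textsl{Ann.\ Henri Poincar\'e} \textbf{7} (2006) 809.
\bibitem{BrK} D.\ Brydges and T.\ Kennedy, \textsl{J.\ Stat.\ Phys.} \textbf{48} (1987) 19.
\bibitem{CR} C.\ de Calan and V.\ Rivasseau, \textsl{Commun.\ Math.\ Phys.} \textbf{82} (1981) 69.
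\bibitem{DS} W.\ De Roeck and M.\ Salmhofer, \textsl{Commun.\ Math.\ Phys.} \textbf{365} (2019) 773.
\bibitem{DiS} M.\ Dimassi and J.\ Sj\"ostrand, \textsl{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.
\bibitem{DMR} M.\ Disertori, J.\ Magnen, and V.\ Rivasseau, \textsl{Ann.\ Henri Poincar\'e} \textbf{2} (2001) 733.
\bibitem{DR} M.\ Disertori and V.\ Rivasseau, \textsl{Commun.\ Math.\ Phys.} \textbf{215} (2000) 251 and 291.
\bibitem{FST} J.\ Feldman, M.\ Salmhofer, and E.\ Trubowitz, An inversion theorem in Fermi surface theory, \textsl{Comm.\ Pure Appl.\ Math.} \textbf{53} (2000) 1350.
\bibitem{GJMP} A.\ Giuliani, I.\ Jauslin, V.\ Mastropietro, and M.\ Porta, \textsl{Phys.\ Rev.\ B} \textbf{94} (2016) 205139.
\bibitem{GMP1} A.\ Giuliani, V.\ Mastropietro, and M.\ Porta, \textsl{Commun.\ Math.\ Phys.} \textbf{349} (2017) 1107.
\bibitem{GMP2} A.\ Giuliani, V.\ Mastropietro, and M.\ Porta, \textsl{J.\ Stat.\ Phys.} \textbf{180} (2020) 332.
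\bibitem{Ha} M.\ B.\ Hastings, \textsl{J.\ Math.\ Phys.} \textbf{60} (2019) 042201.
\bibitem{HM} M.\ B.\ Hastings and S.\ Michalakis, \textsl{Commun.\ Math.\ Phys.} \textbf{334} (2015) 433.
\bibitem{HS} B.\ Helffer and J.\ Sj\"ostrand, \textsl{Ann.\ Inst.\ H.\ Poincar\'e Phys.\ Th\'eor.} \textbf{52} (1990) 303.
\bibitem{KP} R.\ Koteck\'y and D.\ Preiss, \textsl{Commun.\ Math.\ Phys.} \textbf{103} (1986) 491.
\bibitem{Lu} J.\ M.\ Luttinger, \textsl{Phys.\ Rev.} \textbf{121} (1961) 1251.
\bibitem{MR} J.\ Magnen and V.\ Rivasseau, \textsl{Math.\ Phys.\ Electron.\ J.} \textbf{1} (1995), paper 3.
\bibitem{NW} C.\ St.\ J.\ A.\ Nash-Williams, \textsl{J.\ London Math.\ Soc.} \textbf{39} (1964) 12.
\bibitem{NTW} Q.\ Niu, D.\ J.\ Thouless, and Y.-S.\ Wu, \textsl{Phys.\ Rev.\ B} \textbf{31} (1985) 3372.
\bibitem{OT} S.\ Ok and C.\ Thomassen, \textsl{J.\ Graph Theory} \textbf{84} (2017) 286.
\bibitem{On} L.\ Onsager, \textsl{Phil.\ Mag.} \textbf{43} (1952) 1006.
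\bibitem{St} P.\ St\v reda, \textsl{J.\ Phys.\ C} \textbf{15} (1982) L717.
\bibitem{TKNN} D.\ J.\ Thouless, M.\ Kohmoto, M.\ P.\ Nightingale, and M.\ den Nijs, \textsl{Phys.\ Rev.\ Lett.} \textbf{49} (1982) 405.
\bibitem{Zw} M.\ Zworski, \textsl{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}

\end{document}
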